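\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{fct}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Algebraic independence of Painlev\'e transcendents with varying monodromy: $P_{VI}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We prove an Ax--Lindemann--Weierstrass theorem for the sixth Painlev\'e equation. Let $y(t;x)$ be the solution with monodromy data $x$, and let both the times $t_i$ and the data $x_i$ be algebraic functions on a variety $V$. Then the $2n$ functions $y(t_i;x_i)$, $y'(t_i;x_i)$ are algebraically independent over $\C(V)$, unless one of the $n$ families is constant or classical, or two of them differ by an Okamoto transformation. We assume only that at most one of the three linear coefficients of the monodromy cubic vanishes. Every equation outside Picard's class can be folded to such an equation. Constant $x_i$ give Nagloo's theorem for generic $P_{VI}$. Constant $t_i$ give an Ax--Lindemann theorem for the inverse Riemann--Hilbert map at every fixed time.
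\end{abstract}
\maketitle

\section{Introduction}

The algebraic independence theorem for the generic sixth Painlev\'e equation, conjectured by Nagloo and Pillay \cite{NP2} and proved by Nagloo \cite{Nag}, says that distinct solutions $y_1,\dots,y_n$ satisfy $tr.deg_{\C(t)}\C(t)(y_1,y_1',\dots,y_n,y_n')=2n$. We write the equation as the Hamiltonian system
\[
S_{VI}(\ba):\qquad q'=\frac{\partial H}{\partial p},\quad p'=-\frac{\partial H}{\partial q},\qquad t(t-1)H=R(q)p^2-b(q)p+\kappa(q-t),
\]
where $\alpha_0+\alpha_1+2\alpha_2+\alpha_3+\alpha_4=1$, $\kappa=\alpha_2(\alpha_1+\alpha_2)$ and
\[
R(q)=q(q-1)(q-t),\qquad b(q)=\alpha_4(q-1)(q-t)+\alpha_3q(q-t)+(\alpha_0-1)q(q-1).
\]
The function $y=q$ solves $P_{VI}$ with parameters $\frac12(\alpha_1^2,-\alpha_4^2,\alpha_3^2,1-\alpha_0^2)$. Since $t(t-1)y'=2R(q)p-b(q)$, the coordinates $(y,y')$ and $(q,p)$ are birationally equivalent for each $t\neq0,1$. The equation is \emph{generic} if $\alpha_0,\alpha_1,\alpha_3,\alpha_4$ are algebraically independent over $\Q$.

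Solutions are labelled by their monodromy data, which are the points of the cubic surface
\begin{equation}\label{cubic}
S:\qquad \xi_1^2+\xi_2^2+\xi_3^2-\xi_1\xi_2\xi_3+A\xi_1+B\xi_2+C\xi_3=D .
\end{equation}
Here $a_j=2\cos\pi\alpha_j$ for $j=0,3,4$, $a_1=-2\cos\pi\alpha_1$, and
\[
A=a_4a_0+a_3a_1,\quad B=a_0a_3+a_4a_1,\quad C=a_4a_3+a_0a_1,\quad D=4-\textstyle\sum a_j^2-\prod a_j .
\]
We call the equation \emph{reduced} if at most one of $A,B,C$ is zero. Generic equations are reduced. We call $x\in S$ \emph{classical} if it belongs to a Riccati or an algebraic solution. Let $\mathcal M(\ba)\to T=\C\setminus\{0,1\}$ be Okamoto's phase space. Its fibre $M_t$ is a smooth surface containing the $(q,p)$-plane as a dense open set. For a smooth point $x\in S$ and a point $\tau$ over $t$ in the universal cover $\widetilde T$, let $m(\tau;x)\in M_t$ be the value at $\tau$ of the solution with monodromy $x$.

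Algebraic independence was first proved for $P_I$ by Nishioka \cite{Nis}, then for generic $P_{II}$, $P_{IV}$ and $P_V$ by Nagloo and Pillay \cite{NP1}, and for generic $P_{III}$ and $P_{VI}$ in \cite{Nag}. Freitag and Nagloo \cite{FN} studied relations between different equations, and Eagles and Nagloo \cite{EN} classified all relations in the second family. These results concern fixed solutions as functions of $t$. For uniformizing maps one has Ax--Lindemann--Weierstrass theorems, in which all the arguments may be algebraic functions \cite{Pila,CFN}. Pila and Tsimerman \cite{PT} have recently treated Ax--Schanuel for the Riemann--Hilbert correspondence in rank one. In this paper we let both arguments of $m(\tau;x)$ vary.

\begin{thm}\label{main}
Let $V$ be a smooth irreducible complex variety with universal cover $\widetilde V$. For $i=1,\dots,n$, take a reduced equation $S_{VI}(\ba^i)$, a morphism $t_i\colon V\to T$ with a lift $\tau_i\colon\widetilde V\to\widetilde T$, and a morphism $x_i$ from $V$ to the smooth locus of the cubic $S_i$. Put $m_i=m(\tau_i;x_i)$, and assume that
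\begin{enumerate}
\item[(i)] for each $i$, either $x_i$ is nonconstant, or $t_i$ is nonconstant and $x_i$ is a nonclassical constant;
\item[(ii)] for $i\ne j$, no Okamoto transformation takes the map $m_i$ to the map $m_j$.
\end{enumerate}
Then the coordinates $q_i,p_i$ of $m_i$ are meromorphic on $\widetilde V$, and
\[
tr.deg_{\C(V)}\C(V)(q_1,p_1,\dots,q_n,p_n)=2n .
\]
\end{thm}

Conditions (i) and (ii) are clearly necessary. Equations that are not reduced are discussed in Remark \ref{fold}. For one generic equation the theorem takes the following form.

\begin{cor}\label{gen}
Let $\ba$ be generic. Let $t\colon V\to T$ and $x_1,\dots,x_n\colon V\to S$ be morphisms, with the $x_i$ distinct and each pair $(t,x_i)$ nonconstant, and let $\tau$ be a lift of $t$. Then the $2n$ functions $y(\tau;x_i)$, $y'(\tau;x_i)$ are algebraically independent over $\C(V)$.
\end{cor}

Here $y'$ is the partial derivative in time. The case $V=T$ with constant $x_i$ is the theorem of \cite{Nag} for $P_{VI}$. At the other extreme, $t$ may be any constant. The corollary then says that an irreducible subvariety of $S^n$ has Zariski dense image in $M_t^n$, unless it satisfies an equation $x_i=x_j$ or $x_i=\mathrm{const}$.

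When $x$ varies there is no differential equation to work with, and our proof is analytic. Its idea is easiest to see at a fixed time. As $x$ tends to infinity, $m(\tau;x)$ has a divergent asymptotic expansion. There are two steps: (i) the Stokes phenomenon forces these expansions to be algebraically independent; (ii) a relation along a curve in $S^n$ produces a relation between the expansions. If the time varies, we reach infinity in $S^n$ by turning repeatedly around a fixed singularity.

Several of these ideas are borrowed. The expansion comes from the WKB method \cite{KT,GMN}, whose link with Fenchel--Nielsen coordinates appears in \cite{HN}. The view of the Riemann--Hilbert map at infinity as a sectorial normalization is that of \cite{LTV,ELO}. The principle that Stokes operators preserve algebraic relations is due to Ramis \cite{Ram}, and the derivations in Lemma \ref{stokes} are alien derivations in the sense of \'Ecalle. We prove the forms of these statements that we need.

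Section 2 contains the expansion and the independence result for it. In Section 3 we deduce Theorem \ref{main}, treating constant and variable times in turn.

\section{An independence result for the expansions at infinity}

\subsection{Traces}
Fix $\ba$ and $t$, and write $M=M_t$. To a point $(q,p)$ with $R(q)\neq0$ one attaches the equation $\psi''+\pi_1\psi'+\pi_2\psi=0$ in a variable $w$, where
\begin{equation}\label{lin}
\begin{split}
\pi_1&=\frac{1-\alpha_4}{w}+\frac{1-\alpha_3}{w-1}+\frac{1-\alpha_0}{w-t}-\frac1{w-q},\\
\pi_2&=\frac{\kappa}{w(w-1)}-\frac{t(t-1)H}{R(w)}+\frac{q(q-1)p}{w(w-1)(w-q)}
\end{split}
\end{equation}
(see \cite{IKSY}). The singularity $w=q$ is apparent. After multiplying $\psi$ by $w^{-\alpha_4/2}(w-1)^{-\alpha_3/2}(w-t)^{-\alpha_0/2}$, the monodromy lies in $SL_2(\C)$.

Let $\Lambda$ be the period lattice of $dw/\sqrt{R(w)}$, let $E=\C/\Lambda$, and let $E^\circ=E\setminus E[2]$. The function $w(z)=4\wp(z)+(1+t)/3$ satisfies $w'^2=R(w)$. For a primitive $\gamma\in\Lambda$, a closed straight line in $E^\circ$ of direction $\gamma$ projects to a simple closed curve in $\C\setminus\{0,1,t\}$. Let $f(\gamma)=f(-\gamma)$ be \emph{minus} the trace of the monodromy along this curve. We call $f$ the \emph{trace function}. The following facts are standard.

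\begin{fct}[\cite{CL,IIS2}]\label{traces}
Write $A_\gamma$ for $A$, $B$ or $C$ according to the class of $\gamma$ in $\Lambda/2\Lambda$. For every basis $(\gamma,\delta)$ of $\Lambda$, the functions $f(\gamma),f(\delta),f(\gamma+\delta)$ identify $S$ with the cubic \eqref{cubic} with coefficients $A_\gamma,A_\delta,A_{\gamma+\delta},D$. Moreover
\[
f(\gamma+\delta)+f(\gamma-\delta)=f(\gamma)f(\delta)-A_{\gamma+\delta}.
\]
The group $\Gamma=\pi_1(T)$ acts on $S$ by $f\mapsto f\circ\rho$, where $\rho$ runs over the level two congruence subgroup of $PSL(\Lambda)$. Loops around $0,1,\infty$ act by nontrivial unipotent elements.
\end{fct}

\begin{fct}[\cite{IIS2,Iw1,Iw2}]\label{rh}
The monodromy map $\RH\colon M\to S$ is an analytic minimal resolution of singularities. It pulls back $d\xi_1\wedge d\xi_2/(2\xi_3-\xi_1\xi_2+C)$ to a nonzero constant multiple of $dp\wedge dq$. A point of $S$ is classical if and only if its $\Gamma$-orbit is finite.
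\end{fct}

\begin{fct}[{\cite[Theorem D]{CL}}]\label{nocurve}
No algebraic curve in $S$ is invariant under a subgroup of finite index in $\Gamma$. Hence the orbit of a nonclassical point under such a subgroup is Zariski dense, and only countably many points are classical.
\end{fct}

A \emph{similarity} from $(\ba,t)$ to $(\ba',t')$ is a pair $(\nu,\chi)$, where $\nu\in\C^*$ and $\chi\colon\Lambda\to\{\pm1\}$ is a character, such that
\[
\nu\Lambda=\Lambda',\qquad A'_{\nu\gamma}=\chi(\gamma)A_\gamma,\qquad D'=D .
\]
It acts on trace functions by $f'(\nu\gamma)=\chi(\gamma)f(\gamma)$.

\begin{fct}[\cite{Ok,NTY,IIS1,MV}]\label{okamoto}
The Okamoto transformations form a countable group. They act by algebraic isomorphisms $\mathcal M(\ba)\to\mathcal M(\ba')$ covering automorphisms of $T$. On each fibre they induce a similarity, and every similarity is induced by one of them.
\end{fct}

Let $(\gamma,\delta)$ be a basis, and write $f(\gamma)=\xi=U+U^{-1}$ with $U^2\neq1$. Solving the recurrence of Fact \ref{traces} gives
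\begin{equation}\label{twist}
f(\delta+k\gamma)=XU^k+X'U^{-k}+\frac{2A_{\delta+k\gamma}+\xi A_{\delta+(k+1)\gamma}}{\xi^2-4}\qquad(k\in\Z)
\end{equation}
for some $X,X'\in\C$. The equation of the cubic becomes $XX'=\Phi_\gamma(U)$, where
\[
\Phi_\gamma(U)=\frac{\xi^2+A_\gamma\xi-D}{\xi^2-4}+\frac{A_\delta^2+A_{\gamma+\delta}^2+\xi A_\delta A_{\gamma+\delta}}{(\xi^2-4)^2}.
\]
Define an even function $\Omega$ on $\Lambda\setminus\{0\}$ by the expansions $\log\Phi_\gamma(U)=\sum_{k\ge1}\Omega(k\gamma)U^{-k}$ at $U=\infty$. Then
\begin{equation}\label{Omega}
\Omega(\gamma)=A_\gamma,\qquad \Omega(2\gamma)=4-D-\tfrac12A_\gamma^2 .
\end{equation}
Call $U$ \emph{admissible} if $U^2\ne1$ and $\Phi_\gamma(U)\neq0$.

Let $G=\operatorname{Hom}(\Lambda,\C^*)$, and write $g^\omega$ for the value of $g\in G$ at $\omega\in\Lambda$. If $g^\gamma$ is admissible, then $U=g^\gamma$ and $X=g^\delta$ define a smooth point of $S$. We denote its preimage in $M$ by $\sigma_{\gamma,\delta}(g)$. From \eqref{twist} we get $\sigma_{\gamma,\delta}=\sigma_{-\gamma,\delta}=\sigma_{\gamma,\delta+\gamma}$, and
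\begin{equation}\label{wall}
\sigma_{\gamma,-\delta}(g)=\sigma_{\gamma,\delta}(\tilde g),\qquad\text{where}\quad \tilde g^\gamma=g^\gamma,\quad \tilde g^\delta=\Phi_\gamma(g^\gamma)\,g^\delta .
\end{equation}
In these coordinates the two-form of Fact \ref{rh} is $\pm\,d\log U\wedge d\log X$.

\subsection{The expansion}
Let $\zeta$ be the Weierstrass zeta function and put $\eta(\omega)=\zeta(z+\omega)-\zeta(z)$. By Legendre's relation, the formula
\[
g^\omega=\exp\big(\omega W-\eta(\omega)Z\big)
\]
identifies $G$ with the quotient of the $(Z,W)$-plane by $\{(\omega,\eta(\omega)):\omega\in\Lambda\}$. Thus $Z\colon G\to E$ is a homomorphism. Its kernel consists of the characters $\e(u)\colon\omega\mapsto e^{u\omega}$ with $u\in\C$. The functions $Z$ and $P=W-\zeta(Z)$ identify $G^\circ=Z^{-1}(E^\circ)$ with $E^\circ\times\C$, and multiplication by $\e(u)$ adds $u$ to $P$. We call a map \emph{area preserving} if it pulls back $dp\wedge dq$ to $dZ\wedge dW$.

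A \emph{region} for vectors $\gamma_1,\dots,\gamma_r$ is a subset of $G^\circ$ given by conditions of the following form: $Z$ lies in a compact subset of $E^\circ$, $\re(\gamma_jP)\geq\varepsilon|P|$ for all $j$ and some $\varepsilon>0$, and $|P|$ is sufficiently large. All estimates below are uniform on regions. Each region has a neighbourhood of fixed size inside a larger region. So, by Cauchy's inequalities, the estimates may be differentiated in $Z$ and $W$.

\begin{lem}\label{wkb}
There is a pair $\widehat N$ of formal series $\sum_{k\geq-1}N_k(Z)P^{-k}$, with coefficients holomorphic on $E^\circ$, having the following properties.
\begin{enumerate}
\item[(a)] For $g$ in a region for a basis $(\gamma_1,\gamma_2)$, there is a unique point $N_{\gamma_1,\gamma_2}(g)\in M$ with
\[
f(\gamma_1)=g^{\gamma_1},\qquad f(\gamma_2)=g^{\gamma_2},\qquad |f(\gamma_1+\gamma_2)|>|f(\gamma_1-\gamma_2)|.
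\]
It lies in the $(q,p)$-plane, is holomorphic in $g$, and has asymptotic expansion $\widehat N$. For any primitive $\gamma$, it satisfies $f(\gamma)/g^\gamma\to1$ on regions for $\gamma_1,\gamma_2,\gamma$.
\item[(b)] If $(\gamma_1',\gamma_2')$ is a basis contained in $\mathbb N\gamma_1+\mathbb N\gamma_2$, then on regions for $\gamma_1,\gamma_2$
\[
N_{\gamma_1',\gamma_2'}-N_{\gamma_1,\gamma_2}=O\big(|P|(|g^{-\gamma_1}|+|g^{-\gamma_2}|)\big).
\]
\item[(c)] Let $(\gamma,\delta)$ be a basis. On a region for $\gamma$ we have, for each large $k$,
\[
\sigma_{\gamma,\delta}-N_{\delta+k\gamma,\delta+(k+1)\gamma}=O\big(|Pg^{-\delta-k\gamma}|\big).
\]
The same holds with $k=0$ on the part of a region for $\delta$ where $g^\gamma$ has a fixed admissible value.
\item[(d)] The maps $\sigma_{\gamma,\delta}$ and $\widehat N$ are area preserving.
\end{enumerate}
\end{lem}

\begin{proof}
For $z\in E^\circ$ and $\lambda\in\C$ put $q=w(z)$, $r=-w'(z)$ and $p=\lambda/r$. Pull the linear equation \eqref{lin} back by $w=w(\theta)$ and remove its first order term. This changes the monodromy only by signs, and gives
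\[
\frac{d^2\varphi}{d\theta^2}=(\lambda^2-\lambda h_1+h_0)\varphi,\qquad h_1=\frac{b(q)+q(q-1)}{r}+\frac r{w(\theta)-q}.
\]
Here $h_0,h_1$ do not depend on $\lambda$, and are elliptic in $\theta$ with poles in $E[2]\cup\{\pm z\}$. The Riccati equation for $\varphi'/\varphi$ has a formal solution $\lambda-h_1/2+\sum_{k\ge1}s_k\lambda^{-k}$ with coefficients of the same kind.

Working locally in $z$, choose a closed line of direction $\gamma$ avoiding these poles, and let $\re(\gamma\lambda)\geq\varepsilon|\lambda|$. The correction $\phi$ needed to make the truncation of order $k$ an exact solution satisfies
\[
\phi'+2\lambda\phi=O(\lambda^{-k})+O(1)\phi-\phi^2 .
\]
On continuous periodic functions on the line, $d/d\theta+2\lambda$ has an inverse of norm at most $|\gamma|/(2\re\gamma\lambda)$. The contraction principle therefore gives a periodic solution $\phi=O(\lambda^{-k-1})$. The exponential of the period of $\varphi'/\varphi$ is an eigenvalue of the monodromy, and the other eigenvalue is its inverse. Hence
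\begin{equation}\label{logf}
\log f(\gamma)\sim\gamma\lambda+\sum_{k\geq0}L_k(\gamma,z)\lambda^{-k}.
\end{equation}
By uniqueness of asymptotic expansions, $e^{L_0}$ and the $L_k$ with $k\ge1$ do not depend on the line, so they are holomorphic on $E^\circ$. Since $r/(w(\theta)-q)=\zeta(\theta+z)-\zeta(\theta-z)-2\zeta(z)$, we have
\begin{equation}\label{L0}
L_0(\gamma,z)\equiv-\eta(\gamma)z+\gamma\Big(\zeta(z)-\frac{b(q)+q(q-1)}{2r}\Big)\pmod{\pi i}.
\end{equation}

Now let $(\gamma_1,\gamma_2)$ be a basis, with $\re(\gamma_j\lambda)\geq\varepsilon|\lambda|$. By \eqref{logf}, the quotient $f(\gamma_1+\gamma_2)/f(\gamma_1)f(\gamma_2)$ is bounded away from $0$ and $\infty$. Dividing the cubic by $f(\gamma_1)^2f(\gamma_2)^2$ then gives
\begin{equation}\label{mult}
f(\gamma_1+\gamma_2)=f(\gamma_1)f(\gamma_2)\big(1+O(|f(\gamma_1)|^{-1}+|f(\gamma_2)|^{-1})\big).
\end{equation}
So $L_k(\gamma_1+\gamma_2)=L_k(\gamma_1)+L_k(\gamma_2)$ for every basis, modulo $2\pi i$ if $k=0$. By Euclid's algorithm, each $L_k$ extends to a homomorphism on $\Lambda$.

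Define $g(z,\lambda)\in G$ by $g^{\gamma_j}=f(\gamma_j)$. By \eqref{logf} and \eqref{L0}, its coordinates have full expansions in $1/\lambda$ that do not depend on the basis and that begin
\[
Z=z+Z_*+O(1/\lambda),\qquad P=\lambda+P_0(z)+O(1/\lambda),
\]
with $Z_*\in E[2]$ constant. This is a small perturbation of a biholomorphism of $E^\circ\times\C$. On each region it therefore has a holomorphic right inverse, which is asymptotic to the formal inverse. Composing these inverses with $(z,\lambda)\mapsto(q,p)$ gives $N_{\gamma_1,\gamma_2}$ and $\widehat N$. The numbers $f(\gamma_1\pm\gamma_2)$ are the two roots of the cubic in its third variable. So the conditions in (a) define a single smooth point of $S$, and (a) follows from \eqref{mult} and \eqref{logf}.

At the point $N_{\gamma_1,\gamma_2}(g)$, repeated use of \eqref{mult} gives $f(\gamma_j')=g^{\gamma_j'}(1+O(|g^{-\gamma_1}|+|g^{-\gamma_2}|))$. By (a), this point is the value of $N_{\gamma_1',\gamma_2'}$ at a correspondingly close point of $G$. The derivatives of $N_{\gamma_1',\gamma_2'}$ are $O(|P|)$, which proves (b). Part (c) follows in the same way from \eqref{twist}, which gives $f(\omega)=g^\omega+O(1)$ for the two basis vectors $\omega$. Here $f(\gamma)$ is the smaller root. Finally, $\sigma_{\gamma,\delta}$ has constant Jacobian by Fact \ref{rh}. By (c) this is also the Jacobian of $\widehat N$, whose leading term is $1$ because $dp\wedge dq=dz\wedge d\lambda$.
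\end{proof}

\subsection{Independence}
Take $n$ reduced equations and $n$ times, with lattices $\Lambda_i$, groups $G_i$ and so on. Take also $c_i\in G_i^\circ$ and $u_i\in\C^*$. We call the pairs $(c_i,u_i)$ and $(c_j,u_j)$ \emph{similar} if there is a similarity $(\nu,\chi)$ with $u_i=\nu u_j$ and $c_j^{\nu\omega}=\chi(\omega)c_i^\omega$ for all $\omega\in\Lambda_i$.

Let $\mathcal P$ be the ring of polynomials in the Taylor coefficients of $n$ germs of maps $(\C^2,0)\to\C^2$. We regard a germ at a point of $G_i$ as a germ at $0$ by translation in $(Z,W)$. Evaluating $F\in\mathcal P$ on the Taylor coefficients of the $\widehat N_i$ at the points $c_i\e(u_i\lambda)$ gives a series $\widehat F\in\C((1/\lambda))$. Let
\[
\fp=\{F\in\mathcal P:\widehat F=0\}.
\]

\begin{prop}\label{formal}
Suppose that no two of the pairs $(c_i,u_i)$ are similar. Then every $F\in\fp$ vanishes on all $n$-tuples of area preserving germs. In particular, the $2n$ coordinates of the $\widehat N_i(c_i\e(u_i\lambda))$ are algebraically independent over $\C$.
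\end{prop}

Give $G_i$ the Poisson bracket $\{g^\omega,g^{\omega'}\}=\im(\overline{u_i\omega}\,u_i\omega')\,g^{\omega+\omega'}$. Let $h$ be a holomorphic function near the points $c_i$ of the disjoint union $\bigsqcup G_i$. Composing germs at the $c_i$ with the flow of $\{h,\cdot\}$ and differentiating defines a derivation $\partial_h$ of $\mathcal P$. We have $[\partial_h,\partial_{h'}]=\pm\partial_{\{h,h'\}}$. For $\mu\in\C^*$ define $h_\mu$ on $G_i$ by
\[
h_\mu(g)=\frac{\Omega_i(k\gamma)}{k\operatorname{vol}(\C/u_i\Lambda_i)}\,g^{-k\gamma}\qquad\text{if $\mu=ku_i\gamma$ with $k\geq1$ and $\gamma$ primitive},
\]
and by $h_\mu=0$ if $\mu\notin u_i\Lambda_i$.

\begin{lem}\label{stokes}
For every $\mu\in\C^*$ we have $\partial_{h_\mu}\fp\subset\fp$.
\end{lem}

\begin{proof}
Let $F\in\fp$. Consider a closed sector in the $\lambda$-plane and, for each $i$, a basis of $\Lambda_i$ whose two vectors satisfy $\re(u_i\gamma\lambda)>0$ on the sector. Evaluate $F$ on the corresponding maps of Lemma \ref{wkb}(a) at the points $c_i\e(u_i\lambda)$. We call the resulting function of $\lambda$ a \emph{realization} of $F$. Its asymptotic expansion is $\widehat F=0$.

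\smallskip
\noindent{\bf Claim:} Every realization of $F$ is $O(e^{-\varepsilon|\lambda|})$ for some $\varepsilon>0$.

\noindent{\em Proof:} Enlarge the sector slightly, and complete it to a covering of a punctured neighbourhood of $\infty$ by sectors carrying realizations. We may arrange that they overlap only in thin sectors, around rays on which no $\re(u_i\omega\lambda)$ with $\omega\neq0$ vanishes. On such a ray the positive vectors of $\Lambda_i$ fill a half-plane with irrational boundary. Hence any two positive bases lie in the cone of a third positive basis. By Lemma \ref{wkb}(b), neighbouring realizations differ by $O(e^{-\varepsilon|\lambda|})$. By the Ramis--Sibuya theorem \cite{Lod}, bounded holomorphic functions with such differences have Gevrey asymptotics of order one. A function with zero Gevrey expansion of order one is exponentially small. This proves the claim.

\smallskip
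Rotating $\lambda$ and all the $u_i$, we may assume that $\mu>0$. Only finitely many $\mu'\in(0,\mu)$ have $h_{\mu'}\neq0$, and by induction we may assume the lemma for these. For each $i$ we choose maps $N_i^+$ and $N_i^-$, which can be used on the closed first and fourth quadrants respectively. Below, $k$ is a large integer.

Suppose first that $u_i\gamma>0$ for some primitive $\gamma\in\Lambda_i$. Complete $\gamma$ to a basis with $\im(u_i\delta)<0$, and put $N_i^\pm=N_{\pm\delta+k\gamma,\pm\delta+(k+1)\gamma}$. By Lemma \ref{wkb}(c), these agree with $\sigma_{\gamma,\pm\delta}$ up to $O(e^{-(\mu+1)\lambda})$ for real $\lambda\to+\infty$. The map $g\mapsto\tilde g$ of \eqref{wall} is the time one flow of $\sum_{\mu'>0}h_{\mu'}$, and the terms of this sum Poisson commute.

Suppose next that $u_i\Lambda_i$ contains no positive real number. Continued fractions give a basis with $\im(u_i\gamma_1)<0<\im(u_i\gamma_2)$ and $\re(u_i\gamma_j)>\mu+2$. Put $N_i^+=N_{\gamma_1,k\gamma_1+\gamma_2}$ and $N_i^-=N_{\gamma_2,\gamma_1+k\gamma_2}$. By Lemma \ref{wkb}(b), they differ by $O(e^{-(\mu+1)\lambda})$ for real $\lambda$. In this case all $h_{\mu'}$ with $\mu'>0$ vanish on $G_i$.

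In both cases, $N_i^-$ is the composite of $N_i^+$ with the time one flow of $\sum_{\mu'>0}h_{\mu'}$, up to $O(e^{-(\mu+1)\lambda})$. This holds on a neighbourhood of fixed size of $c_i\e(u_i\lambda)$, on which $N_i^+=O(\lambda)$. Translation by $\e(u_i\lambda)$ multiplies $h_{\mu'}$ by $e^{-\mu'\lambda}$. Denote the two realizations by superscripts $\pm$. By Taylor's formula, $F^-$ is given by the expansion of $(\exp(\sum e^{-\mu'\lambda}\partial_{h_{\mu'}})F)^+$. So for real $\lambda$ and some $\varepsilon>0$,
\[
F^-=\sum_{0\leq\mu'\leq\mu}e^{-\mu'\lambda}F_{\mu'}^++e^{-\mu\lambda}(\partial_{h_\mu}F)^++O(e^{-(\mu+\varepsilon)\lambda}).
\]
The sum is finite, and each $F_{\mu'}$ is obtained from $F$ using only derivations $\partial_{h_{\mu''}}$ with $0<\mu''<\mu$. Thus $F_{\mu'}\in\fp$. Denote the sum by $\Sigma$. By the claim, $\Sigma$ is exponentially small in the first quadrant, and $F^-$ in the fourth.

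For large $\lambda_0$, the function
\[
J(\rho)=\int_{\lambda_0}^{\infty}e^{\rho\lambda}(F^--\Sigma)\,d\lambda
\]
is analytic for $\rho<\mu$. For $\rho<0$ we may turn the contours, and obtain
\[
J(\rho)=\int_{\lambda_0}^{\lambda_0-i\infty}e^{\rho\lambda}F^-\,d\lambda-\int_{\lambda_0}^{\lambda_0+i\infty}e^{\rho\lambda}\Sigma\,d\lambda .
\]
The right side is holomorphic in a strip around the whole real axis. So all derivatives of $J$ stay bounded as $\rho$ increases to $\mu$. If $\partial_{h_\mu}F\notin\fp$, then $F^--\Sigma\sim a\lambda^de^{-\mu\lambda}$ for some $a\neq0$ and $d\in\Z$. In that case $J^{(j)}$ is unbounded as soon as $j+d\geq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formal}]
Since the equations are reduced, each $\Lambda_i$ has a basis $(\gamma_i,\delta_i)$ with $A_{\gamma_i}A_{\delta_i}\neq0$. By \eqref{Omega}, $h_{u_i\gamma_i}$ and $h_{u_i\delta_i}$ are nowhere zero on $G_i$, and they are local coordinates at $c_i$.

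\smallskip
\noindent{\bf Claim 1:} The functions $h_\mu$ separate the points $c_i$.

\noindent{\em Proof:} Suppose that $h_\mu(c_i)=h_\mu(c_j)$ for all $\mu$. The $\mu$ with $h_\mu(c_i)\neq0$ generate $u_i\Lambda_i$, so $u_i\Lambda_i=u_j\Lambda_j$. Put $\nu=u_i/u_j$ and $\chi(\omega)=c_j^{\nu\omega}/c_i^\omega$. Then $\Omega_j(\nu\omega)=\chi(\omega)\Omega_i(\omega)$. Both functions $\Omega$ are even, so $\chi^2=1$ at $\gamma_i$ and $\delta_i$, and hence everywhere. By \eqref{Omega}, $(\nu,\chi)$ is a similarity. Therefore $i=j$.

\smallskip
\noindent{\bf Claim 2:} For every $k$, the Lie algebra $\mathfrak h$ generated by the $h_\mu$ realizes arbitrary $k$-jets at $c_1,\dots,c_n$.

\noindent{\em Proof:} Give a monomial $h_{\mu_1}\cdots h_{\mu_r}$ the degree $\mu_1+\dots+\mu_r$. Monomials $h,h'$ of degrees $\mu,\mu'$ satisfy $\{h,h'\}=\im(\bar\mu\mu')hh'$. So if both are in $\mathfrak h$ and $\mu,\mu'$ are $\mathbb R$-independent, then $hh'\in\mathfrak h$. In particular, $h_{a,b}=h_{u_i\gamma_i}^ah_{u_i\delta_i}^b\in\mathfrak h$ for all $a,b\geq1$.

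Fix $i$. By Claim 1 there is a finite dimensional space $\mathcal A$ of polynomials in the $h_\mu$ whose $k$-jets are arbitrary at $c_i$ and zero at the other $c_j$. Multiplying in one factor at a time, we see that $h_{a,b}\mathcal A\subset\mathfrak h$, provided that the degree of $h_{a,b}$ avoids finitely many real affine lines. This can be arranged. Since $h_{a,b}(c_i)\neq0$, the claim follows.

\smallskip
For a given $F$, the polynomial $\partial_hF$ depends only on a finite jet of $h$. So Lemma \ref{stokes} and Claim 2 give $\partial_h\fp\subset\fp$ for every $h$.

Let $J_k$ be the variety of $n$-tuples of $k$-jets of area preserving germs. By Lemma \ref{wkb}(d), the elements of $\fp$ that involve only $k$-jets define a subvariety $Y_k\subset J_k$. The group of $n$-tuples of area preserving $k$-jets fixing the origin is connected, and it acts transitively on the fibres of $J_k\to J_0=\C^{2n}$. Its Lie algebra acts by derivations $\partial_h$, so the group preserves $Y_k$. Hence $Y_k$ is the preimage of $Y_0$.

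Finally, suppose that $F(q_1,p_1,\dots,q_n,p_n)\in\fp$ is nonzero and of least degree. Apply the derivations given by $\partial/\partial Z$ and $\partial/\partial W$ on $G_i$. As $\widehat N_i$ has invertible Jacobian, $\partial F/\partial q_i$ and $\partial F/\partial p_i$ lie in $\fp$, so they vanish. Thus $F$ is a nonzero constant, which is absurd. Hence $Y_k=J_k$ for all $k$.
\end{proof}

\section{Algebraic independence of families of $P_{VI}$ transcendents}

We first pass from relations between values to relations between expansions. Every $d\in G$ is uniquely a product $d=k\,\e(u)$ with $k$ a unitary character. The number $u$ is determined by $\re(u\omega)=\log|d^\omega|$.

\begin{lem}\label{rec}
Let $c_i\in G_i^\circ$ and $d_i=k_i\e(u_i)$ with $u_i\neq0$. Let $k_0$ belong to a compact torus, and let $K$ be the closed group generated by $k=(k_0,k_1,\dots,k_n)$. For $a\in K$ near $1$, let $F_a$ vary continuously in a finite dimensional subspace of $\mathcal P$. Consider the integers $l\to+\infty$ with $k^l$ in a small neighbourhood of $1$. Suppose that $F_{k^l}$, evaluated at the points $c_id_i^l$ on maps asymptotic there to the $\widehat N_i$, is $O(l^{-j})$ for every $j$. Then $F_1\in\fp$.
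\end{lem}

\begin{proof}
We have $c_id_i^l=c_ik_i^l\e(u_il)$. So the quantity in question has an expansion $\sum_{j\geq j_0}\phi_j(k^l)l^{-j}$, where the $\phi_j$ are continuous near $1\in K$ and $\sum\phi_j(1)\lambda^{-j}=\widehat F_1$. Every point of $K$ is a limit of $k^l$ along a sequence $l\to+\infty$. By induction on $j$, every $\phi_j$ vanishes near $1$.
\end{proof}

\subsection{Constant times}
Here we prove a stronger, local statement. Let $\mathcal K$ be the field of germs of meromorphic functions at $s=0$.

\begin{prop}\label{arcs}
Fix $n$ reduced equations and $n$ times. Let $x_i\in S_i(\mathcal K)$ have a pole at $s=0$, and put $m_i(s)=\RH^{-1}(x_i(s))$. Suppose that no two of the $x_i$ are related by a similarity. Then the $2n$ coordinates of the $m_i(s)$ are algebraically independent over $\mathcal K$.
\end{prop}

\begin{proof}
Consider first one of the arcs. Choose a basis $(\gamma,\delta)$ such that $f(\gamma)$ has a pole, and let $U\in\mathcal K$ be the root of $U+U^{-1}=f(\gamma)$ that has a pole. By \eqref{twist}, we have $X\in\mathcal K^*$. So
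\[
m(s)=\sigma_{\gamma,\delta}(g(s)),\qquad g(s)^\omega=s^{-\ell(\omega)}c(s)^\omega,
\]
where $c$ is a holomorphic germ with values in $G$, and $\ell\colon\Lambda\to\Z$ is a homomorphism with $\ell(\gamma)>0$. Define $u$ by $\re(u\omega)=\ell(\omega)$.

As $s$ decreases to $0$, the point $Z(s^{-\ell}c(0))$ runs along a straight line in $E$. When it is away from $E[2]$, we have $P(g(s))=-u\log s+O(1)$. By Lemma \ref{wkb}(a) and (c), the point $m(s)$ then lies in the $(q,p)$-plane, and $f(\gamma')$ has a pole of order $\ell(\gamma')$ whenever $\ell(\gamma')>0$. So the arc determines $\ell$ up to sign, and any primitive $\gamma'$ with $\ell(\gamma')>0$ may replace $\gamma$ without changing $\ell$.

Call $i$ and $j$ equivalent if some similarity $(\nu,\chi)$ satisfies $\ell_j\circ\nu=\ell_i$, that is, $u_i=\nu u_j$. By Fact \ref{okamoto} we may assume that equivalent indices have the same equation, the same time and the same $\ell$. We use the same map $\sigma_{\gamma,\delta}$ for all of them. After rescaling $s$, we may also assume that $c_i(0)\in G_i^\circ$ for all $i$.

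Divide each equivalence class into \emph{groups} according to the value of $c_i(0)$. A similarity of a reduced equation to itself with $\nu=1$ has $\chi=1$. So the pairs $(c_i(0),u_i)$ of different groups are not similar, and Proposition \ref{formal} applies with one index for each group. Write $c_i(s)=c_i(0)\exp\epsilon_i(s)$, where $\epsilon_i(s)$ lies in the $(Z,W)$-plane and $\epsilon_i(0)=0$. Within a group the $\epsilon_i$ are distinct.

Suppose that $Q(s,m_1(s),\dots,m_n(s))=0$, where $Q$ is a polynomial with coefficients holomorphic at $s=0$. Take one germ $\varphi_{[i]}\colon(\C^2,0)\to\C^2$ for each group $[i]$, and expand
\begin{equation}\label{Fj}
Q\big(s,\varphi_{[1]}(\epsilon_1(s)),\dots,\varphi_{[n]}(\epsilon_n(s))\big)=\sum_{j\geq0}s^jF_j(\varphi),\qquad F_j\in\mathcal P .
\end{equation}
We show by induction on $j$ that $F_j$ vanishes on area preserving germs. Put $s=e^{-l}$ and $d_i^\omega=e^{\ell_i(\omega)}$. For $l$ as in Lemma \ref{rec}, take for $\varphi_{[i]}$ the germ of the chosen map $\sigma_{\gamma,\delta}$ at $c_i(0)d_i^l$. The left side of \eqref{Fj} is then zero. The terms before $F_j$ vanish by Lemma \ref{wkb}(d). The germs are $O(l)$ on a neighbourhood of fixed size, so $F_j(\varphi)=O(l^re^{-l})$ for some $r$. By Lemma \ref{rec} we have $F_j\in\fp$, and Proposition \ref{formal} completes the induction.

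Thus the left side of \eqref{Fj} vanishes whenever the $\varphi_{[i]}$, written in the order $(p,q)$, are composites of polynomial shears $(Z,W)\mapsto(Z+a(W),W)$ and $(Z,W)\mapsto(Z,W+a(Z))$. This is a polynomial identity in the coefficients of the shears, so it remains true for coefficients in $\mathcal K$. By Lagrange interpolation, such composites act transitively on tuples of distinct points of $\mathcal K^2$. Hence $Q=0$.
\end{proof}

\subsection{Variable times}
A loop around a fixed singularity produces a sequence of the following kind. Fix $n$ reduced equations and $n$ times, points $m_i\in M_i$ with trace functions $f_i$, and a nonempty set $I_0\subset\{1,\dots,n\}$. For $i\in I_0$ take a basis $(\gamma_i,\delta_i)$ and an even integer $r_i\neq0$. Let $\rho_i$ fix $\gamma_i$ and send $\delta_i$ to $\delta_i+r_i\gamma_i$. Write $f_i(\gamma_i)=U_i+U_i^{-1}$, and assume that
\begin{equation}\label{good}
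U_i\text{ is admissible}\qquad\text{and}\qquad\frac{\log U_i}{2\pi\sqrt{-1}}\notin\Q+\Q\,\frac{\delta_i}{\gamma_i}.
\end{equation}
Let $m_i(l)$ be the point with trace function $f_i\circ\rho_i^l$. For $i\notin I_0$ put $m_i(l)=m_i$.

\begin{prop}\label{loops}
Suppose that, for each $l\in\Z$, no two of the points $m_i(l)$ with $i\in I_0$ are related by a similarity. Then the Zariski closure $Y$ of the sequence $(m_1(l),\dots,m_n(l))_{l\in\Z}$ contains
\[
\prod_{i\in I}M_i\times\{(m_j(l))_{j\notin I}\}
\]
for some $l$ and some nonempty $I\subset I_0$.
\end{prop}

\begin{proof}
By \eqref{twist}, we have $m_i(l)=\sigma_{\gamma_i,\delta_i}(c_id_i^l)$ for $i\in I_0$, where $d_i^{\gamma_i}=1$ and $d_i^{\delta_i}=U_i^{r_i}$. Legendre's relation gives
\[
Z(d_i)=\pm\gamma_i\log(d_i^{\delta_i})/2\pi\sqrt{-1},
\]
which has infinite order by \eqref{good}. Using $\sigma_{\gamma_i,-\delta_i}$ instead inverts the multiplier $U_i^{r_i}$.

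\smallskip
\noindent{\bf Case 1:} The set $I=\{i\in I_0:|d_i^{\delta_i}|\neq1\}$ is nonempty.

We may assume that $|d_i^{\delta_i}|>1$ for $i\in I$. After shifting $l$, we may also assume that $c_i\in G_i^\circ$ for $i\in I$. Write $d_i=k_i\e(u_i)$, so that $\re(u_i\gamma_i)=0<\re(u_i\delta_i)$.

Suppose that $(\nu,\chi)$ is a similarity of the pairs $(c_i,u_i)$ and $(c_j,u_j)$. Then $\nu\gamma_i=\pm\gamma_j$ and $\nu\delta_i\in\delta_j+\Z\gamma_j$. By \eqref{twist} the similarity takes $m_i(0)$ to $m_j(0)$, so $i=j$. Thus Proposition \ref{formal} applies to the indices in $I$.

The point $(m_j(l))_{j\notin I}$ is a continuous function of $k_0^l$, where $k_0=(d_j^{\delta_j})_{j\in I_0\setminus I}$ lies in a compact torus. Let $O$ be an affine neighbourhood of $(m_j(0))_{j\notin I}$, and let $F$ be a regular function on $\C^{2|I|}\times O$ that vanishes on $Y$. By Lemmas \ref{wkb}(c) and \ref{rec}, the polynomial $F(\,\cdot\,,(m_j(0))_{j\notin I})$ lies in $\fp$. By Proposition \ref{formal} it is zero, as required.

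\smallskip
\noindent{\bf Case 2:} We have $|d_i^{\delta_i}|=1$ for all $i\in I_0$.

Multiplying the coordinates $X_i$ of the points $m_i$ by arbitrary nonzero numbers defines a holomorphic map $(\C^*)^{I_0}\to\prod M_i$. The preimage of $Y$ is analytic, and it contains the compact group $K$ generated by $(d_i^{\delta_i})_{i\in I_0}$. So it contains the exponential of the complex span of $\operatorname{Lie}K$. No $d_i^{\delta_i}$ is a root of unity, so this span contains a real vector $(b_i)$ with all $b_i\neq0$.

We may therefore replace $d_i^{\delta_i}$ by $e^{b_i}$, and the new sequence still lies in $Y$. After scaling $(b_i)$, every $Z(d_i)$ has infinite order. Now repeat Case 1 with $I=I_0$. The new $d_i$ satisfy $d_i^\omega=e^{\re(u_i\omega)}$, so a similarity between pairs $(c_id_i^l,u_i)$ is also one between the pairs $(c_i,u_i)$. The shift of $l$ thus creates no similarity, and the argument goes through.
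\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal N$ be the fibre product over $V$ of the spaces $t_i^*\mathcal M(\ba^i)$. Let $Y$ be the Zariski closure of the image of $(m_1,\dots,m_n)\colon\widetilde V\to\mathcal N$. We must show that $Y=\mathcal N$. By (ii) and Fact \ref{okamoto}, the points of $\widetilde V$ at which two of the $m_i$ are related by a similarity lie in countably many proper analytic subsets.

We may assume that $V$ is an affine curve. Indeed, if $Y\neq\mathcal N$, choose a point outside these subsets, over which the fibre of $Y$ is a proper subset. Then restrict to a smooth curve through its image, on which all the nonconstant $t_i$ and $x_i$ stay nonconstant.

We argue by induction on $n$, the case $n=0$ being trivial. Call a point $\tilde v\in\widetilde V$ over $v$ \emph{saturated} if the fibre $Y_v$ contains $\prod_{i\in I}M_{t_i(v)}\times\{(m_j(\tilde v))_{j\notin I}\}$ for some nonempty $I$. It suffices to find uncountably many saturated points. For then one set $I$ serves for uncountably many of them. In the fibre product of the factors outside $I$, the points whose whole preimage lies in $Y$ form a Zariski closed set. This set contains the images of uncountably many points of $\widetilde V$, and hence the image of $\widetilde V$. By induction it is everything, so $Y=\mathcal N$.

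Suppose first that all the $t_i$ are constant, so that all the $x_i$ are nonconstant. Take a place of $V$ at infinity where $x_1$ has a pole, and let $I$ be the set of $i$ such that $x_i$ has a pole there. For $j\notin I$, the map $m_j$ extends holomorphically to this place, since $\RH$ is a resolution. An equation of $Y$ therefore gives a polynomial relation over $\mathcal K$ between the $m_i$ with $i\in I$. By Proposition \ref{arcs} this relation is trivial. So all points near the place are saturated.

Suppose now that some time, say $t_1$, is nonconstant. Outside a countable set of points $v\in V$, the following hold at every $\tilde v$ over $v$.
\begin{itemize}
\item No two of the $m_i(\tilde v)$ are related by a similarity.
\item No $x_i(v)$ is classical. This follows from (i) and Fact \ref{nocurve}.
\item If $t_i$ is nonconstant, $(\gamma,\delta)$ is a basis and $f_i(\gamma)=U+U^{-1}$, then $U^a\neq\exp(2\pi\sqrt{-1}\,b\,\delta/\gamma)$ for all integers $a$ and $b\neq0$.
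\end{itemize}
For the last point, note that $U$ is algebraic over $\C(V)$ and the exponential is not. Indeed, $t$ is a modular function of $\delta/\gamma$ and has a natural boundary.

Fix such a $v$. Take a place of $V$ at infinity where $t_1$ vanishes, and let $I_0$ be the set of $i$ such that $t_i$ tends to $0$, $1$ or $\infty$ there. By Fact \ref{traces}, a loop around this place acts by a nontrivial unipotent $\rho_i$ for $i\in I_0$, and trivially for the other $i$. Let $\gamma_i$ be a primitive vector fixed by $\rho_i$.

As $\tilde v$ runs over the points above $v$, the tuple $(f_i)_{i\in I_0}$ runs over an orbit of $\pi_1(V)$ in $\prod_{i\in I_0}S_i$. For $i\in I_0$, the image of $\pi_1(V)$ in $\Gamma$ has finite index, so by Fact \ref{nocurve} the orbit is Zariski dense in each factor. The irreducible components of its Zariski closure are permuted transitively. Hence each of them dominates each factor.

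All the traces at all these points lie in one finitely generated field, and only finitely many roots of unity have degree at most two over it. So, apart from finitely many values of $f_i(\gamma_i)$, the number $U_i$ is admissible and is not a root of unity. By the previous paragraph we can choose $\tilde v$ so as to avoid these values for all $i\in I_0$ at once. Then \eqref{good} holds. Proposition \ref{loops} now gives a saturated point over $v$. There are uncountably many such $v$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gen}]
A generic equation has no Riccati or algebraic solutions \cite{NP2}. So $S$ is smooth and (i) holds. We have $A\pm B=(a_4\pm a_3)(a_0\pm a_1)$, and similarly for the other pairs. For generic $\ba$ these products are nonzero, so $A^2,B^2,C^2$ are distinct. In particular, the equation is reduced. If $(\nu,\chi)$ is a similarity from $(\ba,t)$ to itself, then $\nu$ acts trivially on $\Lambda/2\Lambda$. Hence $\nu=\pm1$ and $\chi=1$, and the similarity fixes every trace function. Since the $x_i$ are distinct, (ii) follows from Fact \ref{okamoto}.
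\end{proof}

\begin{rem}\label{fold}
Suppose that an equation is not reduced, say $B=C=0$. Up to Okamoto transformations it then admits the quadratic folding of \cite{TOS}, which is algebraic in $(t,q,p)$. By \cite[Theorems 1.1 and 1.2]{MV}, this folding is also polynomial on $S$, and the new cubic has linear coefficients $2A$, $4-D$, $2A$. So at most two foldings lead to a reduced equation, to which Theorem \ref{main} applies, unless $(A,B,C,D)=(0,0,0,4)$. That is Picard's class, where the conclusion is false because the addition law of $\wp$ relates different solutions.

Two questions are left open here. We do not treat $P_{III}$, and we do not prove the full Ax--Schanuel inequality, in which the $t_i$ and $x_i$ would be arbitrary analytic functions.
\end{rem}

\end{document}
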